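\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\title{\textbf{Maximal functions associated with plane curves of limited smoothness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Stein and Iosevich--Sawyer predicts that Fourier decay of order $1/q$, $q\ge2$, makes the maximal operator of a smooth hypersurface bounded on $L^p$ for $p>q$. We ask how much smoothness this needs in the plane. For $q<4$ we prove the implication for every convex curve, with no regularity assumption. For $q>6$ we construct a convex $C^2$ curve with this decay whose maximal operator is unbounded on every $L^p$, $p<\infty$. For each $k\ge6$ we show that the implication holds for all closed $C^k$ curves if and only if $q\le k$. In particular it fails in every class of finite smoothness.
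\end{abstract}

\tableofcontents

\section{Introduction.}

For a compactly supported positive measure $\sigma$ on $\R^n$, consider
\[
\M f(x):=\sup_{t>0}\int|f(x+ty)|\,d\sigma(y),\qquad f\in C_c(\R^n).
\]
When $\sigma$ is the measure on the sphere, $\M$ is bounded on $L^p$ exactly for $p>n/(n-1)$. This is due to Stein \cite{St} for $n\ge3$ and to Bourgain \cite{Bo} for $n=2$. Mockenhaupt, Seeger and Sogge \cite{MSS} later derived Bourgain's theorem from local smoothing.

For other measures, the usual substitute for curvature is the estimate
\begin{equation}\label{D}
|\widehat\sigma(\xi)|\le C(1+|\xi|)^{-1/q}.
\end{equation}
If $q<2$, Rubio de Francia \cite{RdF} showed that \eqref{D} alone gives boundedness for $p>1+q/2$. For smooth hypersurfaces, Stein ($q=2$) and Iosevich and Sawyer \cite{IS} ($q\ge2$) conjectured that
\begin{equation}\label{Conj}
\eqref{D}\quad\Longrightarrow\quad\M\text{ is bounded on $L^p$ for all }p>q.
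\end{equation}
This is known for smooth plane curves by Iosevich \cite{Io}, for convex hypersurfaces of finite line type \cite{IS}, for transversal surfaces in $\R^3$ by Ikromov, Kempe and M\"uller \cite{IKM}, and for $q=2$ by Oh \cite{Oh}. All these results assume smoothness. For curves of class $C^2$, Pramanik, Yang and Zahl \cite{PYZ} treated maximal functions of Wolff's type.

\subsection{Outline of the problem and statement of main theorems.}

From now on $\sigma$ is arc length on a closed plane curve $S$. There are three situations.

(1) $S$ is $C^\infty$. Then \eqref{D} forces finite type, and \cite{Io} applies.

(2) $S$ is the boundary of an arbitrary convex body. Then \eqref{D} is a condition on the lengths of caps, and $S$ may look like a polygon at infinitely many scales.

(3) $S$ is $C^k$ for a finite $k$.

Neither side of \eqref{Conj} refers to derivatives of $S$, so the question makes sense in (2) and (3). To our knowledge it has been open in both cases, as has the weaker question whether \eqref{D} gives boundedness for some finite $p$.

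\begin{thm}\label{T1}
Let $S$ be the boundary of any convex body in $\R^2$. If \eqref{D} holds for some $2\le q<4$, then $\M$ is bounded on $L^p(\R^2)$ for every $p>q$.
\end{thm}

\begin{rem}
The range is sharp up to the endpoint; see the Appendix. The case $q=2$ extends Bourgain's theorem to all convex curves whose curvature measure dominates a positive multiple of arc length.
\end{rem}

For slower decay, even the weaker question has a negative answer.

\begin{thm}\label{T2}
For every $q>6$ there is a closed convex $C^2$ curve around the origin, smooth and positively curved except at one point, such that \eqref{D} holds and $\M$ is unbounded on $L^p(\R^2)$ for every $p<\infty$.
\end{thm}

\begin{thm}\label{T3}
Let $k\ge3$ be an integer.
\begin{enumerate}
\item[(i)] If $2\le q\le k$, then \eqref{Conj} holds for every closed $C^k$ curve.
\item[(ii)] If $q>\max\{k,6\}$, there is a closed convex $C^k$ curve around the origin which satisfies \eqref{D} and for which $\M$ is unbounded on $L^p$ whenever
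\[
p<q+\frac{(q-6)(q-k)}{3(k-2)}.
\]
\end{enumerate}
Thus, for $k\ge6$, the implication \eqref{Conj} holds in the class $C^k$ if and only if $q\le k$.
\end{thm}

\begin{rem}
The product of $\sigma$ with a smooth bump on $\R^{n-2}$ still satisfies \eqref{D}. The examples use only $1\le t\le4$, so \eqref{Conj} fails for $C^k$ hypersurfaces for every $k$ in every dimension. We do not decide the $C^\infty$ conjecture in higher dimensions, and the range $4\le q\le6$ remains open for general convex curves.
\end{rem}

\subsection{Organization of the article.}

The dyadic rescaling in Section 2.3 follows Li \cite{Li}, which builds on \cite{Io}. In Li's scheme one cuts the curve near a degenerate point, maps each arc linearly to unit size, and proves a smoothing estimate that survives the failure of uniform cinematic curvature among the rescaled arcs. In \cite{Li} these arcs are smooth and depend on one small parameter. A convex curve can degenerate everywhere, so we rescale at every node of a tree of arcs, and the rescaled family consists of all convex arcs.

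Section 2 reduces the positive results to a dyadic estimate, which is proved in Sections 3 and 4. The only deep input is Roy's uniform decoupling theorem \cite{Roy}. We pass from curves to cones as in Pramanik--Seeger \cite{PS}. Lemma \ref{weighted} is a form of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{CLPY} for a weighted formulation. Refined decoupling was applied to related projection problems in \cite{G6}, and the sharp maximal theorem for smooth nondegenerate space curves is in \cite{GOS}. Here positivity lets us bound the weight by the operator being estimated, and then absorb it.

In Section 5 the same rescaling plants a nearly polygonal arc at every dyadic scale. The test functions come from the lattice configurations of incidence geometry; compare \cite{El}.

\textbf{Conventions}: We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. For convex $\phi$, the symbol $\phi'$ denotes the right derivative. The parameters $\lambda,\mu$ are powers of two. We fix $\phi_0\in C_c^\infty(-2,2)$ with $\phi_0=1$ on $[-1,1]$, and put $\beta_1(\xi)=\phi_0(|\xi|)$ and $\beta_\mu(\xi)=\phi_0(|\xi|/\mu)-\phi_0(2|\xi|/\mu)$ for $\mu\ge2$.

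\section{Maximal functions associated with convex curves in the plane.}

\subsection{Background on decoupling and auxiliary results.}

For a convex Lipschitz function $\phi$ and an interval $I$ with endpoints $a<a'$, set
\[
d_\phi(I):=(a'-a)\big(\phi'(a'-)-\phi'(a+)\big).
\]
Over $I$, the graph lies within $d_\phi(I)$ of any line supporting it at an interior point of $I$. By Cauchy--Schwarz,
\begin{equation}\label{super}
\sum_nd_\phi(I_n)^{1/2}\le d_\phi(I)^{1/2}\qquad\text{for disjoint }I_n\subset I.
\end{equation}
Following Seeger and Ziesler \cite{SZ}, we define the \emph{$\kappa$-partition} of $[a,a']$ as follows. Put $a_0=a$, and let $a_{n+1}\le a'$ be the largest point with $d_\phi([a_n,a_{n+1}])\le\kappa$. The union of two consecutive intervals has $d_\phi>\kappa$. Every interval except the last satisfies
\begin{equation}\label{greedy}
(a_{n+1}-a_n)\big(\phi'(a_{n+1})-\phi'(a_n)\big)\ge\kappa .
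\end{equation}

The next theorem extends that of Bourgain and Demeter \cite{BD} to arbitrary convex curves.

\begin{thm}[Roy \cite{Roy}]\label{Roy}
Let $\phi$ be convex and $1$-Lipschitz on $[0,1]$, let $0<\kappa\le1$, and let $\{I_n\}$ be the $\kappa$-partition. If $\widehat{f_n}$ is supported in $\{(v,c):v\in I_n,\ |c-\phi(v)|\le\kappa\}$, then for every $\epsilon>0$
\begin{equation}\label{dec}
\Big\|\sum_nf_n\Big\|_{L^6(\R^2)}\le C_\epsilon\kappa^{-\epsilon}\Big(\sum_n\|f_n\|_{L^6(\R^2)}^2\Big)^{1/2},
\end{equation}
with $C_\epsilon$ independent of $\phi$.
\end{thm}

The particular partition is immaterial, as the following consequence shows.

\begin{lem}\label{flex}
Let $A\ge1$, $0<\kappa\le1$, and let $\phi$ be convex and $1$-Lipschitz on $\R$. Let $J_n\subset[-A,A]$ be intervals with overlap at most $A$ and $d_\phi(J_n)\ge\kappa$. If $\widehat{f_n}$ is supported in $\{v\in J_n,\ |c-\phi(v)|\le A\,d_\phi(J_n)\}$, then \eqref{dec} holds with a constant $C_{A,\epsilon}$.
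\end{lem}

\begin{proof}
At a logarithmic cost, assume $\kappa'\le d_\phi(J_n)\le2\kappa'$ for some $\kappa'\ge\kappa$. By \eqref{super} we may assume $\kappa'\le1$, since otherwise there are $O_A(1)$ intervals. Take the $2A\kappa'$-partition of $[-A,A]$. Each $J_n$ meets at most three of its intervals. By \eqref{super}, each of its intervals meets $O_A(1)$ of the $J_n$. Projections to vertical strips are uniformly bounded on $L^6$, so the claim follows from Theorem \ref{Roy} after a dilation.
\end{proof}

\begin{lem}\label{caps}
Let $q>1$. If \eqref{D} holds, every strip of width $w$ has $\sigma$-measure $\lesssim w^{1/q}$. Hence every arc of $S$ that is a rotated graph of a convex Lipschitz function $\gamma$ satisfies
\begin{equation}\label{H}
d_\gamma(I)\ge c|I|^q\qquad\text{for all intervals }I.
\end{equation}
Conversely, if $S$ is a finite union of such arcs satisfying \eqref{H}, then \eqref{D} holds.
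\end{lem}

\begin{proof}
Majorizing the strip by a Fej\'er kernel bounds its measure by $Cw\int_0^{1/w}r^{-1/q}dr$.

Conversely, for large $|\xi|$, the function $\xi_1+\xi_2\gamma'(s)$ is monotone. By \eqref{H}, it is smaller than $|\xi|^{1/q}$ in modulus only on an interval of length $\lesssim|\xi|^{-1/q}$. Off this interval use van der Corput's first derivative test, noting that $(1+\gamma'^2)^{1/2}$ has bounded variation.
\end{proof}

\subsection{The proof for convex curves.}

Let $\mathcal G(q,c)$ be the class of convex $\gamma$ on $[0,1]$ with $\gamma(0)=0$, $|\gamma'|\le1/2$ and \eqref{H}. Write $\Gamma(s)=(s,\gamma(s))$. For $b\in\R^2$ put $B=1+|b|$ and
\[
A_tf(x):=\int_0^1f\big(x+t(b+\Gamma(s))\big)\,ds .
\]
We postpone the proof of the following estimate to Sections 3 and 4.

\begin{thm}\label{dyadic}
Let $\gamma\in\mathcal G(q,c)$ and $2\le q<p\le\min\{4,q+1\}$. For $\lambda\ge2$ and $\epsilon>0$,
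\[
\Big\|\sup_{1\le t\le2}|A_t\beta_\lambda(D)f|\Big\|_p\le C_{p,q,c,\epsilon}\,B^{1/p}\lambda^{1/p-1/q+\epsilon}\|f\|_p .
\]
\end{thm}

\begin{prop}\label{global}
If $\gamma\in\mathcal G(q,c)$, $2\le q<4$ and $p>q$, then
\[
\Big\|\sup_{t>0}|A_tf|\Big\|_p\le C_{p,q,c}\,B^{1/p}\|f\|_p .
\]
\end{prop}

\begin{proof}
By interpolation with $L^\infty$, assume $p\le\min\{4,q+1\}$. For $2^l\le t\le2^{l+1}$ write $f=\sum_{\lambda\ge1}\beta_\lambda(2^lD)f$.

The term $\lambda=1$ is at most $C\int|f(x+tb+ty)|(1+|y|)^{-10}dy$. Its supremum is bounded on $L^\infty$ uniformly in $b$. It is also dominated by $CB$ times the Hardy--Littlewood operator for the dilates of one centered $B\times1$ rectangle. So its $L^p$ norm is $\lesssim B^{1/p}\|f\|_p$.

For $\lambda\ge2$, bound the supremum over $l$ by the $\ell^p$ norm and apply Theorem \ref{dyadic} after scaling. If $\tilde\beta$ is a smooth annular cutoff, then $\sum_l\|\tilde\beta(2^l\lambda^{-1}D)f\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$. The resulting series in $\lambda$ converges for small $\epsilon$.
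\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Cover $S$ by finitely many arcs, each of which is $b+\Gamma([0,1])$ after a linear change of variables. By Lemma \ref{caps} we can arrange $\gamma\in\mathcal G(q,c)$. Linear maps commute with dilations, so Proposition \ref{global} applies.
\end{proof}

\subsection{The proof for $C^k$ curves with $q\le k$.}

Near a point $y_0$ we may write $S=\{y_0+(s,\gamma(s))\}$ with $\gamma(0)=\gamma'(0)=0$. If $\gamma^{(i)}(0)=0$ for all $2\le i\le q$, then $\gamma(s)=o(|s|^q)$ because $q\le k$. This contradicts the strip estimate in Lemma \ref{caps}. Hence $|\gamma''(s)|\approx|s|^{j-2}$ near $0$ for some integer $2\le j\le q$.

A diagonal linear map sends the arc $2^{-l}\le\pm s\le2^{1-l}$ to $b_l+\Gamma_l([0,1])$. Here $|b_l|\lesssim2^{lj}$ and $\gamma_l\in\mathcal G(2,c)$, with $c$ independent of $l$. By Proposition \ref{global}, this arc contributes $O(2^{-l}2^{lj/p})$ to the norm. This is summable for $p>q$, and compactness gives Theorem \ref{T3}(i). \qed

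\section{A model operator with independent inputs.}

Fix $\gamma,q,p,b$ as in Theorem \ref{dyadic}. For a family $F=(F_s)_{0\le s\le1}$ of functions on $\R^2$, and a function $g$ on $\R^3$, set
\[
TF(x,t):=\int_0^1F_s(x+t\Gamma(s))\,ds,\qquad
\|g\|_*^p:=\int\sup_{1\le t\le2}|g(x+tb,t)|^p\,dx .
\]
Let $\cN(\lambda)$ be the least constant such that
\[
\|TF\|_*^p\le\cN(\lambda)\int_0^1\|F_s\|_p^p\,ds
\]
whenever all $\widehat{F_s}$ are supported in $\{|\xi|\le\lambda\}$.

\begin{thm}\label{model}
For every $\epsilon>0$ we have $\cN(\lambda)\lesssim_\epsilon B\lambda^{1-(p-1)/q+\epsilon}$.
\end{thm}

Put $k_\mu(z)=\mu^3(1+\mu|z|)^{-10}$ on $\R^3$. Since $\int\sup_tk_\mu((x+tb,t)-z')\,dx\lesssim B\mu$ for every $z'$, we have
\begin{equation}\label{sob}
0\le H\lesssim H*k_\mu\quad\Longrightarrow\quad\int\sup_tH(x+tb,t)\,dx\lesssim B\mu\int_{\R^3}H .
\end{equation}
Fix a Schwartz function $\rho$ with $\operatorname{supp}\widehat\rho\subset[-1,1]$, $\rho(0)=0$ and $|\rho|\ge1$ on $[1,2]$. Applying \eqref{sob} to $|\rho(t)TF|^p$ gives
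\begin{equation}\label{apriori}
\cN(\lambda)\lesssim B\lambda<\infty .
\end{equation}

\subsection{A tree of arcs.}

Let $K\ge100$ be a large integer, to be fixed in terms of $\epsilon$. Put $\cP_0=\{[0,1]\}$. Obtain $\cP_{j+1}$ by taking the $K^{-j-1}$-partition of every $I\in\cP_j$; its members are the \emph{children} of $I$. Intervals in different generations count as different.

Let $a_I$ be the left endpoint of $I$, and put $u_I=\gamma'(a_I)$. Define
\[
\ell_{[0,1]}=1,\qquad\ell_{I'}=\max\{|I'|,\ell_I/K\}\ \text{ for a child $I'$ of $I$},\qquad
\Delta_I=K^{-j}/\ell_I\ \text{ for }I\in\cP_j .
\]
Induction on $j$ and \eqref{H} give the following for $I\in\cP_j$.
\begin{enumerate}
\item[(a)] $|I|\le\ell_I\lesssim K^{-j/q}$, and $\gamma'$ varies by at most $\Delta_I$ in the interior of $I$.
\item[(b)] For a child $I'$, we have $\ell_{I'}\le\ell_I$ and $\Delta_I/K\le\Delta_{I'}\le\Delta_I$.
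\end{enumerate}
If a child $I'$ is followed by another child $I''$, then \eqref{greedy} gives $K^{-j-1}/|I'|\le u_{I''}-u_{I'}\le\Delta_I$. Hence:
\begin{enumerate}
\item[(c)] If $I'$ is not the last child, then $\ell_{I'}=|I'|$ and $u_{I''}\ge u_{I'}+\Delta_{I'}$. In particular, $I$ has at most $K+1$ children.
\end{enumerate}

Fix $\mu\ge2$. For $\zeta=(\xi,\eta)\in\R^2\times\R$, put
\[
L_1^I=\frac{\xi\cdot(1,u_I)}{\mu\Delta_I},\qquad L_2^I=\frac{\eta-\xi\cdot\Gamma(a_I)}{\mu\ell_I\Delta_I},\qquad L_3^I=\frac{\xi_2}\mu .
\]
Let $\theta_I$ be the box on which these three forms are at most $1$ in modulus, and set $\|z\|_I=\sup_{\zeta\in\theta_I}|z\cdot\zeta|$. By (a) and (b),
\begin{equation}\label{nest}
\theta_{I'}\subset3\theta_I\qquad\text{for every descendant $I'$ of }I.
\end{equation}

\subsection{Decomposition of the frequencies.}

Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_n\psi(\cdot-n)=1$. We split $\beta_\mu$ into $O(K)$ slices
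\[
\beta_{\mu,r}(\xi)=\beta_\mu(\xi)\,\psi\big(K(\xi_2/\mu-r)\big),\qquad r\in K^{-1}\Z .
\]
Let $K^J\le\mu<K^{J+1}$. For $s\in I\in\cP_j$, put
\[
\chi_{j,s}(\xi)=\phi_0\big(\xi\cdot\Gamma'(s)/(3\mu\Delta_I)\big).
\]
Note that $\chi_{0,s}=1$ on the support of $\beta_\mu$. If $|r|>1/10$, we write $\beta_{\mu,r}$ as the sum of the \emph{pieces}
\[
m_s=\beta_{\mu,r}\,(\chi_{j,s}-\chi_{j+1,s})\quad(0\le j<J),\qquad m_s=\beta_{\mu,r}\,\chi_{J,s}\quad(j=J).
\]
If $|r|\le1/10$, we regard $m_s=\beta_{\mu,r}$ as a single piece with $j=0$. In that case $|\xi\cdot\Gamma'(s)|\ge\mu/3$ on its support.

Fix a piece. Its kernels are bounded in $L^1$, uniformly in $s$ and $\mu$. For $s\in\tau\in\cP_j$ and $m_s(\xi)\ne0$,
\begin{equation}\label{supp}
|\xi\cdot\Gamma'(s)|\le6\mu\Delta_\tau,\qquad\text{and}\qquad|\xi\cdot\Gamma'(s)|\ge\mu\Delta_\tau/K\ \text{ if }j<J .
\end{equation}
If $j=J$, then instead $|\tau|\le K(\mu\Delta_\tau)^{-1}$. Define
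\[
g_\tau(x,t):=\rho(t)\int_\tau\big(m_s(D)F_s\big)(x+t\Gamma(s))\,ds,\qquad\tau\in\cP_j .
\]
On the Fourier support of the integrand we have $|\eta-\xi\cdot\Gamma(s)|\le1\le\mu K^{-j}$. Together with \eqref{supp} and (a), this shows that
\begin{equation}\label{supp2}
\operatorname{supp}\widehat{g_\tau}\subset9\theta_\tau\cap\{|\xi_2/\mu-r|\le1/K\}.
\end{equation}

\subsection{A weighted inequality.}

Take $W\approx(1+|z|)^{-10}$ on $\R^3$ with $\widehat W$ supported in $[-1,1]^3$. For instance, convolve $(1+|z|)^{-10}$ with $|h|^2$, where $h\ne0$ is a Schwartz function with small Fourier support. Let $W_\tau$ be the $L^1$-normalized linear image of $W$ with Fourier support in $K^{-1}\theta_\tau$.

Discard the $\tau$ with $g_\tau=0$. For $I\in\cP_i$, $i\le j$, put
\[
S_\tau=|g_\tau|*W_\tau,\qquad g_I=\sum_{\tau\subset I}g_\tau,\qquad S_I=\sum_{\tau\subset I}S_\tau .
\]
Write $g$ and $S_*$ for these sums when $I=[0,1]$. By \eqref{supp2}, $|g_\tau|\lesssim K^3S_\tau$. By \eqref{nest}, there is an absolute constant $C$ such that
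\begin{equation}\label{slow}
S_\tau(z)\le C(1+\|z-z'\|_I/K)^{10}S_\tau(z')\qquad(\tau\subset I).
\end{equation}

\begin{lem}\label{weighted}
Let $I\in\cP_i$, $i<j$, have children $I_n$. With $C_\epsilon$ independent of $K$,
\[
\int|g_I|^6S_I^{p-6}\le C_\epsilon K^\epsilon\sum_n\int|g_{I_n}|^6S_{I_n}^{p-6}.
\]
\end{lem}

\begin{proof}
Since $j\ge1$, we have $|r|>1/10$. Rescale the arc by setting
\[
\tilde\gamma(y)=\frac{\gamma(a_I+\ell_Iy)-\gamma(a_I)-u_I\ell_Iy}{\ell_I\Delta_I},\qquad0\le y\le|I|/\ell_I .
\]
Then $\tilde\gamma$ is convex and $0\le\tilde\gamma'\le1$. Its Legendre transform $\phi(v)=\sup_y(vy-\tilde\gamma(y))$ is convex and $1$-Lipschitz on $\R$.

Let $y_n$ be the rescaled left endpoint of $I_n$. Put $v_n=\tilde\gamma'(y_n)$ and $\Delta_n=\Delta_{I_n}/\Delta_I\in[1/K,1]$. Dropping the superscript $I$, we have the identities
\[
\Delta_nL_1^{I_n}=L_1+L_3v_n,\qquad K^{-1}L_2^{I_n}=L_2-y_nL_1-L_3\tilde\gamma(y_n).
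\]
Use the coordinates $v=-L_1/r$ and $c=-L_2/r$. By \eqref{nest} and \eqref{supp2}, on $\operatorname{supp}\widehat{g_{I_n}}+K^{-1}\theta_I$ we have
\[
v\in J_n:=(v_n-300\Delta_n,\,v_n+300\Delta_n),\qquad c=y_nv-\tilde\gamma(y_n)+O(1/K).
\]
The line $v\mapsto y_nv-\tilde\gamma(y_n)$ supports $\phi$ at $v_n$. Therefore $|c-\phi(v)|\le d_\phi(J_n)+O(1/K)$.

Suppose $I_n$ is not the last child. Both of its rescaled endpoints are subgradients of $\phi$ at points of $J_n$. So by (c),
\[
d_\phi(J_n)\ge\Delta_n|I_n|/\ell_I=1/K .
\]
Also by (c), those $J_n$ for which $\Delta_n$ has a given dyadic size have bounded overlap. There are $O(\log K)$ sizes.

Tile $\R^3$ by cubes $Q$ of side $K$, with centers $z_Q$, in the coordinates dual to $L_1,L_2,L_3$. Take Schwartz bumps $\psi_Q$ adapted to $Q$, with $|\psi_Q|\gtrsim1$ on $Q$ and Fourier support in $K^{-1}\theta_I$. Apply Lemma \ref{flex} and Fubini's theorem to each dyadic size, and add the last child by the triangle inequality. This gives
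\[
\int_Q|g_I|^6\le C_\epsilon K^\epsilon\Big(\sum_n\|\psi_Qg_{I_n}\|_6^2\Big)^3 .
\]
For $x_n\ge0$ and $s_n>0$, H\"older's inequality and $p\le4$ give
\[
\Big(\sum x_n\Big)^3\Big(\sum s_n\Big)^{p-6}\le\Big(\sum s_n\Big)^{p-4}\sum x_n^3s_n^{-2}\le\sum x_n^3s_n^{p-6}.
\]
Use this with $x_n=\|\psi_Qg_{I_n}\|_6^2$ and $s_n=S_{I_n}(z_Q)$. Summing over $Q$ by means of \eqref{slow} proves the lemma.
\end{proof}

Now fix $K$ so large that $C_\epsilon\le K^\epsilon$. From here on, constants may depend on $K$.

\begin{lem}\label{main}
For $2\le\mu\le\lambda$ and every piece,
\[
\|g\|_*^p\lesssim\lambda^{2\epsilon}\Big(B\mu\sum_{\tau\in\cP_j}\|g_\tau\|_p^p\Big)^{p/6}\Big(\cN(\lambda)\int_0^1\|m_s(D)F_s\|_p^p\,ds\Big)^{1-p/6}.
\]
\end{lem}

\begin{proof}
Put $H=|g|^6S_*^{p-6}$. Iterating Lemma \ref{weighted} $j$ times and using $|g_\tau|\lesssim S_\tau$, we get
\[
\int H\lesssim\mu^{2\epsilon}\sum_\tau\|g_\tau\|_p^p .
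\]
The Fourier support of $g$ lies in a ball of radius $C\mu$, so $|g|^6\lesssim|g|^6*\mu^3(1+\mu|\cdot|)^{-50}$. By \eqref{slow} it follows that $H\lesssim H*k_\mu$. Since $|g|^p=H^{p/6}(S_*^p)^{1-p/6}$, H\"older's inequality and \eqref{sob} yield
\[
\|g\|_*^p\lesssim\Big(B\mu\int H\Big)^{p/6}\big(\|S_*\|_*^p\big)^{1-p/6}.
\]
It remains to bound $S_*$. For $s\in\tau$, define
\[
\tilde F_s(x):=\int|m_s(D)F_s|\big(x-x'-t'\Gamma(s)\big)\,W_\tau(x',t')\,dx'dt' .
\]
Then $S_*\lesssim T\tilde F$ and $\|\tilde F_s\|_p\le\|m_s(D)F_s\|_p$. The Fourier transform of $\tilde F_s$ contains the factor $\widehat{W_\tau}(\xi,\xi\cdot\Gamma(s))$, so it is supported in $\{|\xi|\le3\mu/K\}$. The definition of $\cN(\lambda)$ now applies to $\tilde F$.
\end{proof}

\subsection{The proof of Theorem \ref{model}.}

The function $s\mapsto\xi\cdot\Gamma(s)$ is convex or concave. So by \eqref{supp} and the remark following it,
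\[
\big|\{s\in\tau:m_s(\xi)\ne0,\ |\eta-\xi\cdot\Gamma(s)|\le1\}\big|\lesssim(\mu\Delta_\tau)^{-1}.
\]
Plancherel's theorem and Cauchy--Schwarz give $\|g_\tau\|_2^2\lesssim(\mu\Delta_\tau)^{-1}\int_\tau\|F_s\|_2^2\,ds$. Trivially $\|g_\tau\|_\infty\lesssim\ell_\tau\|F\|_\infty$. By interpolation, (a), and $p\le q+1$,
\[
\mu\|g_\tau\|_p^p\lesssim K^j\ell_\tau^{p-1}\int_\tau\|F_s\|_p^p\,ds\lesssim\lambda^{1-(p-1)/q}\int_\tau\|F_s\|_p^p\,ds .
\]
There are $O(\log^2\lambda)$ pieces with $2\le\mu\le\lambda$. The term $\beta_1$ is handled by \eqref{apriori}. Lemma \ref{main} therefore gives
\[
\cN(\lambda)\lesssim B+\lambda^{3\epsilon}\big(B\lambda^{1-(p-1)/q}\big)^{p/6}\cN(\lambda)^{1-p/6}.
\]
Since $\cN(\lambda)$ is finite and $\epsilon$ is arbitrary, the theorem follows. \qed

\section{The dyadic maximal estimate.}

We prove Theorem \ref{dyadic}. Take $F_s=f$ and $\mu=\lambda$. There are $O(\log\lambda)$ pieces, so it suffices to estimate one of them. Two improvements are now available: different arcs see different frequencies of $f$, and the integral in $s$ oscillates.

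If $j=0$, put $f_\tau=f$. Otherwise $|r|>1/10$, and we put
\[
\widehat{f_\tau}(\xi)=\phi_0\Big(\frac{\xi\cdot(1,u_\tau)}{8\lambda\Delta_\tau}\Big)\,\phi_0\big(K(\xi_2/\lambda-r)\big)\,\widehat f(\xi).
\]
Then $m_s(D)f=m_s(D)f_\tau$ for $s\in\tau$. On the support of $\widehat{f_\tau}$ we have $|u_\tau+\xi_1/\xi_2|\lesssim\Delta_\tau$.

These supports overlap $O(\log^2\lambda)$ times. To see this, let $I(\tau)$ be the deepest interval, among $\tau$ and its ancestors, that is not a last child; the root is allowed. The map $\tau\mapsto I(\tau)$ is injective. Moreover $|u_\tau-u_{I(\tau)}|\le\Delta_{I(\tau)}$ and $\Delta_\tau\le\Delta_{I(\tau)}$. By (c), the overlap is bounded once the generation of $I(\tau)$ and the dyadic size of $\Delta_{I(\tau)}$ are fixed. Interpolating between $L^2$ and $L^\infty$, we obtain
\begin{equation}\label{orth}
\sum_{\tau\in\cP_j}\|f_\tau\|_p^p\lesssim(\log\lambda)^2\|f\|_p^p .
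\end{equation}

Next, $s\mapsto m_s(\xi)$ has variation $O(1)$ on $\tau$, because $\gamma'$ is monotone and $\tau$ has at most $K+1$ children. If $j<J$, van der Corput's first derivative test and \eqref{supp} give
\[
\Big|\int_\tau e^{it\xi\cdot\Gamma(s)}m_s(\xi)\,ds\Big|\lesssim(|t|\lambda\Delta_\tau)^{-1}.
\]
If $j=J$, the integral is $O(|\tau|)=O((\lambda\Delta_\tau)^{-1})$. Since $\rho(0)=0$, in both cases
\[
\|g_\tau\|_2\lesssim(\lambda\Delta_\tau)^{-1}\|f_\tau\|_2,\qquad\|g_\tau\|_\infty\lesssim\ell_\tau\|f_\tau\|_\infty .
\]
Put $y=K^j/\lambda\le1$. Interpolation, (a) and \eqref{orth} give
\[
\lambda\sum_\tau\|g_\tau\|_p^p\lesssim\lambda^{-1}K^{2j}\sum_\tau\ell_\tau^p\|f_\tau\|_p^p\lesssim\lambda^{1-p/q+\epsilon}\,y^{2-p/q}\|f\|_p^p .
\]
By Theorem \ref{model}, (a) and \eqref{orth},
\[
\cN(\lambda)\int_0^1\|m_s(D)f\|_p^p\,ds\lesssim\cN(\lambda)\sum_\tau\ell_\tau\|f_\tau\|_p^p\lesssim B\lambda^{1-p/q+2\epsilon}\,y^{-1/q}\|f\|_p^p .
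\]
Insert both bounds in Lemma \ref{main}. The resulting exponent of $y$ is
\[
\frac{p(2q+1-p)-6}{6q}.
\]
It is nonnegative, since $p(2q+1-p)\ge q(q+1)\ge6$ for $q\le p\le q+1$. Hence $\|g\|_*^p\lesssim B\lambda^{1-p/q+4\epsilon}\|f\|_p^p$, which proves Theorem \ref{dyadic}. \qed

\section{Maximal functions associated with nearly polygonal curves.}

\subsection{A model arc.}

\begin{lem}\label{arc}
Let $q>6$, let $N$ be a large integer, and let $|b_2|\ge2(1+|b_1|)$. There are a function $G\in C^\infty[-1,1]$ and compact sets $E,U\subset\R^2$ with the following properties. The constants do not depend on $N$ or $b$.
\begin{enumerate}
\item[(i)] $G(y)=y^2$ for $|y|\ge1/2$, and $|G^{(i)}|\lesssim_i1+N^{i-2}$ for $i\ge0$.
\item[(ii)] $G''>0$, and $d_G(I)\gtrsim|I|^q$ for all intervals $I$.
\item[(iii)] $|E|\gtrsim|b_2|$ and $|U|\lesssim N^{2-q/3}$. For every $x\in E$ there is $t\in[1,4]$ such that
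\[
\big|\{y:x+tb+t(y,G(y))\in U\}\big|\gtrsim1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The arc.} Choose $h\in C_c^\infty(-1/2,1/2)$ with $h''\le2$ and $h(z)=z^2$ for $|z|\le c_0$, where $c_0>0$. This amounts to flattening the parabola convexly near its vertex. Put $\delta=N^{-q}$ and
\[
P(y)=y^2-(1-N^{2-q})N^{-2}\sum_{|n|\le N/10}h(Ny-n).
\]
Then $P''\ge2N^{2-q}$ and $P'(y)=2y+O(1/N)$. The first fact handles intervals of length at most $C/N$ and the second handles longer ones, so $d_P(I)\gtrsim|I|^q$. For $u=n/N$ with $|n|\le N/10$,
\begin{equation}\label{side}
P(y)=2uy-u^2+O(\delta)\qquad\text{if }|y-u|\le c_0/N .
\end{equation}

Take $\chi\in C_c^\infty(-1/2,1/2)$ with $\chi=1$ on $[-1/4,1/4]$. For $\omega$ in a small fixed square $\Omega$ centered at $0$, put
\[
\Phi_\omega(y,z)=\frac{(y+\omega_1\chi(y)z,\ z)}{1+\omega_2\chi(y)z}.
\]
The image of the graph of $P$ under $\Phi_\omega$ is the graph of a function $G$. The new abscissa $Y(y)$ satisfies $Y'\approx1$, and (i) follows from the chain rule.

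For $|y|\le1/4$ the map is projective, and
\[
G''(Y)\,Y'^3=(1+\omega_2P)^{-3}P''.
\]
For $|y|\ge1/4$ we have $P=y^2$, so $G''(Y)=2+O(|\omega|)$. Thus $G''(Y)\approx P''(y)$ everywhere, which gives (ii).

\emph{The sets.} Define the linear forms
\[
\Lambda_u(v)=v_2-2u(v_1-\omega_1v_2)-u^2\omega_2v_2 .
\]
By \eqref{side}, $\Lambda_u(v)=-u^2+O(\delta)$ for $v=\Phi_\omega(y,P(y))$ with $|y-u|\le c_0/N$. Write $x'=x+tb$ and
\[
w=(w_0,w_1,w_2)=(x_2',\ x_1'-\omega_1x_2',\ t+\omega_2x_2').
\]
The map $(x,t)\mapsto w$ preserves volume. For the points $v$ above,
\begin{equation}\label{lin}
\Lambda_u(x'+tv)=w_0-2uw_1-u^2w_2+O(\delta)\qquad(1\le t\le4).
\end{equation}

Let $R=N\delta^{-2/3}$, so that $R\delta=N^{1-q/3}$ is small. Consider the lattice
\[
\mathcal Z=R^{-1}(\Z\times N\Z\times N^2\Z).
\]
Let $X$ be the set of $(x,t)$ for which $w$ lies within $\delta$, in the supremum norm, of a point of $\mathcal Z\cap([-1,1]^2\times[2,3])$. Then $|X|\approx\delta^3R^3N^{-3}=\delta$. On $X$ we have $1\le t\le4$ and $|x'|\lesssim1$.

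For $w\in\mathcal Z$ and $u=n/N$, the number $w_0-2uw_1-u^2w_2$ lies in $R^{-1}\Z$. Put
\[
U=\big\{v:|v|\le C,\ \operatorname{dist}(\Lambda_{n/N}(v),R^{-1}\Z)\le C\delta\ \text{ for some }|n|\le N/10\big\}.
\]
Then $|U|\lesssim NR\delta=N^{2-q/3}$. By \eqref{lin}, for $(x,t)\in X$ all the arcs from \eqref{side} are carried into $U$. Their total length is $\gtrsim1$. Let $E$ be the projection of $X$ to the $x$-plane. It remains to choose $\omega$ so that $|E|\gtrsim|b_2|$.

\emph{The choice of $\omega$.} For fixed $x$, the point $w$ moves with velocity $b_2(1,\vartheta_1,\vartheta_2)$ as $t$ varies. Here
\[
\vartheta_1=b_1/b_2-\omega_1,\qquad\vartheta_2=1/b_2+\omega_2,\qquad|\vartheta_i|\le1 .
\]
If this line meets two of the cubes defining $X$, the difference $w\in\mathcal Z$ of their centers satisfies
\begin{equation}\label{tube}
|w_0|\le2,\qquad|w_i-\vartheta_iw_0|\le4\delta\quad(i=1,2).
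\end{equation}
Let $Z(\omega)$ be the number of solutions $w\in\mathcal Z$ of \eqref{tube}.

If $w_0=0$, then $w=0$. If $w_0=a/R$ with $1\le|a|\le2R$, then $|w_1|,|w_2|\le2|w_0|$. This leaves $O((1+|a|/N)(1+|a|/N^2))$ lattice points. Each of them solves \eqref{tube} for a set of $\omega$ of area $O((R\delta/a)^2)$. Therefore
\[
\int_\Omega Z(\omega)\,d\omega\lesssim1+(R\delta)^2\big(1+N^{-1}\log R+RN^{-3}\big)\lesssim1 .
\]
Choose $\omega$ with $Z(\omega)\lesssim1$. Then for each $x$ the set $\{t:(x,t)\in X\}$ has measure $\lesssim\delta/|b_2|$. Since $|X|\approx\delta$, Fubini's theorem gives $|E|\gtrsim|b_2|$.
\end{proof}

\subsection{Proofs of Theorems \ref{T2} and \ref{T3}(ii).}

Let $k\ge2$ and $q>\max\{k,6\}$; Theorem \ref{T2} is the case $k=2$. Choose $\gamma_0$, smooth away from $0$, such that
\[
\gamma_0(0)=\gamma_0'(0)=0,\qquad\gamma_0''(s)\approx|s|^{q-2},\qquad|\gamma_0^{(i)}(s)|\lesssim_i|s|^{q-i}.
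\]
We also require $\gamma_0''=2L^{q-2}$ on $[3L,5L]$ for every small dyadic $L$. These intervals are disjoint. With $s=4L+Ly$ and $|y|\le1$,
\[
(s,\gamma_0(s)-1)=\mathcal L\big(b+(y,y^2)\big),\qquad\mathcal L(y,z):=\big(Ly,\ \gamma_0'(4L)Ly+L^qz\big),
\]
where $b_1=4$ and $|b_2|\approx L^{-q}$. Put
\[
N=2^{1/L}\quad\text{if }k=2,\qquad N=\Big\lfloor\frac{L^{-(q-k)/(k-2)}}{\log(1/L)}\Big\rfloor\quad\text{if }k\ge3 .
\]
Let $G_L$ be the function given by Lemma \ref{arc} for this $N$ and $b$. Define
\[
\gamma(s)=\gamma_0(s)+L^q\big(G_L(y)-y^2\big)\quad\text{on }[3L,5L],
\]
and $\gamma=\gamma_0$ elsewhere.

Away from $0$, the function $\gamma$ is smooth and $\gamma''>0$. For $2\le i\le k$ we have $|\gamma^{(i)}|\lesssim L^{q-i}N^{i-2}$ on $[3L,5L]$, and this tends to $0$ with $L$. So $\gamma\in C^k$.

Every interval $I$ near $0$ contains an interval $I'$ of comparable length with one of two properties: either $I'$ lies in a single $[3L,5L]$, or $\gamma''\gtrsim|I|^{q-2}$ on $I'$. By Lemma \ref{arc}(ii) and scaling, $d_\gamma(I')\gtrsim|I'|^q$ in both cases. Thus $\gamma$ satisfies \eqref{H}.

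Extend a short arc $\{(s,\gamma(s)-1):|s|\le s_0\}$ to a closed convex curve around the origin, smooth and positively curved away from $(0,-1)$. By Lemma \ref{caps}, it satisfies \eqref{D}.

Finally, take $f\in C_c(\R^2)$ with $f\ge1$ on $\mathcal LU$ and $\|f\|_p^p\le2|\mathcal LU|$. By Lemma \ref{arc}(iii), $\M f\gtrsim L$ on $\mathcal LE$. Hence
\[
\|\M\|_{L^p\to L^p}^p\gtrsim L^p\,\frac{|E|}{|U|}\gtrsim L^{p-q}N^{(q-6)/3}.
\]
Let $L\to0$. If $k=2$, the right side tends to infinity for every finite $p$. If $k\ge3$, it does so for $p<q+\frac{(q-6)(q-k)}{3(k-2)}$. \qed

\section{Appendix.}

\begin{prop}
Let $S$ bound a convex body with the origin in its interior. If $\M$ is bounded on $L^p$, $1<p<\infty$, then \eqref{D} holds with $q=p$.
\end{prop}

\begin{proof}
Suppose an arc of length $\ell$ lies within $w\le1$ of a supporting line $\{\nu\cdot y=h\}$, where $|\nu|=1$ and $h\approx1$. Let $f$ be a continuous majorant of the indicator of $\{|\nu\cdot x|\le2w,\ |x|\le C\}$ with $\|f\|_p^p\lesssim w$. For $|x|\le3h$ with $h\le-\nu\cdot x\le2h$, the choice $t=-\nu\cdot x/h$ gives $\M f(x)\ge\ell$. Thus $\ell^p\lesssim w$, which is \eqref{H} with $q=p$. Now apply Lemma \ref{caps}.
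\end{proof}

Consequently, for such a curve, the infimum of the $p$ for which $\M$ is bounded equals the infimum of the $q$ in \eqref{D}, provided one of the two is less than $4$.

\end{document}
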